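\documentclass[11pt,letterpaper]{article}
\usepackage{amsthm,amsmath,amssymb,geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tM}{\widetilde{M}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\id}{id}

\title{On the noncollapsedness of Type I ancient Ricci flows without curvature sign conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition for a complete Type I ancient Ricci flow, compact or not, to be noncollapsed on all scales. No sign is imposed on the curvature. Collapsing occurs exactly when the fundamental group is infinite or the universal cover has arbitrarily short isometric circle actions without fixed points. We also determine the best noncollapsing constant, up to a factor depending only on the dimension and the Type I constant. In particular, on a manifold of finite homotopy type with nonzero Euler characteristic, every Type I ancient solution is noncollapsed. The results remain true if the rescaled curvature grows quadratically in space with a small coefficient, and the cigar soliton shows that the smallness is needed.
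\end{abstract}

\section{Introduction and Main Results}

Singularities of the Ricci flow are modeled on ancient solutions. By a theorem of Perelman \cite{P}, the models arising from closed manifolds have the following property.

\begin{Definition}
Let $\kappa>0$. We say that a Ricci flow $(M^n,g(t))$ is \emph{$\kappa$-noncollapsed on all scales} if every ball $B_{g(t)}(x,r)$ on which the scalar curvature is at most $r^{-2}$ has volume at least $\kappa r^n$. We write $\kappa_*$ for the supremum of such $\kappa$. If there is none, we set $\kappa_*=0$ and call the flow \emph{collapsed}.
\end{Definition}

In this article, an ancient solution $(M^n,g(t))_{t\in(-\infty,w)}$, $0<w\le\infty$, is always connected and complete, with bounded curvature on compact time intervals. It is of \emph{Type I} if $\limsup_{t\to-\infty}|t|\sup_M|Rm|<\infty$. Problem 9.41 in \cite{CLN} asks whether nonflat Type I ancient solutions with nonnegative curvature operator are noncollapsed. They need not be. Besides products with circles, there are the examples of Fateev and Bakas--Kong--Ni on odd-dimensional spheres \cite{BKN}. Lu--Wang \cite{LW} found many more collapsed Type I solutions on torus bundles.

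In the positive direction, Cheng--Zhang \cite{ChZ} proved that a Type I ancient solution with positive sectional curvature is noncollapsed if it is noncompact, or closed and of even dimension. Their proof rests on the injectivity radius estimates of Gromoll--Meyer and Klingenberg. Lynch--Royo Abrego \cite{LR} later proved a splitting theorem for noncollapsed Type I solutions with nonnegative sectional curvature, which together with \cite{ChZ} shows that the noncompact class is empty. Without curvature signs, the noncollapsedness of a Type I solution is known to be equivalent to an entropy bound \cite{CMZ}. For compact homogeneous solutions, collapsing has been related to torus actions by Krishnan--Pediconi--Sbiti \cite{KPS} and Krishnan--Pediconi \cite{KP}.

We shall characterize the collapsed Type I solutions with no assumption of curvature sign, compactness, or symmetry. The Type I bound can also be weakened, to the condition that
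\begin{equation}\label{hyp}
|Rm|(x,t)\le\frac{K}{|t|}+\delta^2\,\frac{d_{g(t)}(x_0,x)^2}{t^2}\qquad\text{for all }x\in M,\ t\le t_*.
\end{equation}
Here $K\ge1$, $x_0\in M$ and $t_*<0$ are arbitrary, and $\delta=\delta(n)>0$ is a dimensional constant fixed in the proof. Every Type I ancient solution satisfies (\ref{hyp}).

Let $\tM$ be the universal cover, and $\tilde x_0$ a lift of $x_0$. By forward and backward uniqueness \cite{CZhu,Kot}, the isometry group of $(\tM,g(t))$ does not depend on $t$. Let $\mathfrak g$ be its Lie algebra of Killing fields. For $X\in\mathfrak g$, we write $\exp X$ for the time-one map, and we set
\[
\|X\|_t:=\Big(|t|^{-1}|X|_{g(t)}^2+|\nabla X|_{g(t)}^2\Big)^{1/2}(\tilde x_0).
\]

\begin{Theorem}\label{Main1}
An ancient solution satisfying (\ref{hyp}) is collapsed if and only if at least one of the following holds:
\begin{enumerate}
\item[(1)] $\pi_1(M)$ is infinite;
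\item[(2)] there are times $t_i\to-\infty$ and nowhere vanishing $X_i\in\mathfrak g$ with $\exp X_i=\id$ and $\|X_i\|_{t_i}\to0$.
\end{enumerate}
Moreover, if $\pi_1(M)$ is finite and every isometric circle action on $\tM$ has a fixed point, then $\kappa_*\ge c/|\pi_1(M)|$, where $c=c(n,K)>0$.
\end{Theorem}

In fact, the best noncollapsing constant can be read off from the Killing fields.

\begin{Theorem}\label{Main2}
There are positive constants $\varepsilon,c,C$, depending only on $n$ and $K$, with the following property. For an ancient solution satisfying (\ref{hyp}), let
\[
m(t):=\#\big\{X\in\mathfrak g:\ \|X\|_t\le\varepsilon,\ \exp X\text{ is a deck transformation}\big\},
\]
and let $m:=\limsup_{t\to-\infty}m(t)\in[1,\infty]$. Then
\[
\frac cm\le\kappa_*\le\frac Cm .
\]
\end{Theorem}

As a first application, positive curvature may be replaced by a topological hypothesis. Betti numbers are taken with real coefficients.

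\begin{Corollary}\label{Euler}
If $(M,g(t))$ is an ancient solution satisfying (\ref{hyp}), then the total Betti number of $M$ is at most $C(n,K)$. If moreover $\chi(M)\ne0$, and $M$ is simply connected or homotopy equivalent to a finite complex, then $\kappa_*\ge c(n,K)>0$. In particular, this holds whenever $M$ is contractible.
\end{Corollary}

For closed manifolds, the noncollapsing in Corollary \ref{Euler} could also be deduced from the Chern--Gauss--Bonnet formula, so its main content is the noncompact case. The next statement contains both main theorems of \cite{ChZ}.

\begin{Corollary}\label{positive}
Suppose that an ancient solution satisfying (\ref{hyp}) has positive sectional curvature at one time. If it is noncompact, or closed and of even dimension, then $\kappa_*\ge c(n,K)>0$.
\end{Corollary}

\begin{Corollary}\label{four}
An ancient solution satisfying (\ref{hyp}) on a simply connected four-manifold with at most one end has $\kappa_*\ge c(K)>0$.
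\end{Corollary}

The products of the collapsed Type I solution on $\mathbb S^3$ with $\mathbb R^k$ show that Corollary \ref{four} fails with two ends, and in every other dimension $n\ge3$. The smallness of $\delta$ is also necessary. Indeed, the cigar soliton $(e^{4t}+|x|^2)^{-1}|dx|^2$ has $R=4\cosh^{-2}r$, where $r$ is the distance to the tip. A point $x_0$ with $|x_0|=1$ has $r\ge2|t|$ for $t<0$, and hence
\[
R(x,t)\le \frac{16}{|t|}+4\,\frac{d_{g(t)}(x_0,x)^2}{t^2}.
\]
Its product with $\mathbb R^{n-2}$ is a collapsed solution on $\mathbb R^n$. We do not find the best value of $\delta$, nor the growth rate of $m(t)$ on a collapsed solution.

Cheeger--Fukaya--Gromov \cite{CFG} showed that a collapsed metric of bounded curvature is close to one with local symmetries. We need exact and global symmetries, and we obtain them without using that theory. The idea that symmetry improves along the flow is familiar from the works of Brendle \cite{Br} and Lai \cite{La}, where it is carried out near explicit models. Having no model, we use Kostant's connection \cite{Kos} to define a seminorm on $1$-jets of vector fields whose kernel is $\mathfrak g$. A maximum principle on the space of paths shows that this seminorm grows by at most a bounded factor from one scale to the next. On the other hand, each short closed orbit in the frame bundle gives a direction in which it drops by a large factor. Comparing volumes of unit balls, we conclude that at infinitely many scales all such orbits come from Killing fields.

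In section 2 we set up the connection. In section 3 we prove the improvement of symmetry. Theorems \ref{Main1} and \ref{Main2} are proved in section 4, and the corollaries in section 5.

\section{The Killing Connection}

From now on $(M,g(t))$ satisfies (\ref{hyp}). Every cover of $M$ then does so with the same $K$. Constants $C_n$ depend only on $n$, and constants $c,C$ only on $n$ and $K$. We shall impose finitely many smallness conditions on $\delta\le1$, all depending only on $n$.

Unless the variable $t$ appears, we work with the rescaled flow
\[
\hat g(s):=e^sg(-e^{-s}),\qquad \partial_s\hat g=\hat g-2Ric,\qquad s\le s_*:=-\log|t_*|.
\]
Write $d_s(x):=d_{\hat g(s)}(x_0,x)$, and let $B_s$ denote $\hat g(s)$-balls. Put
\[
D:=\sqrt K/\delta,\qquad \rho(r):=\sqrt{K+\delta^2r^2}=\delta\sqrt{D^2+r^2}\ge1 .
\]
Then (\ref{hyp}) reads $|Rm|\le\rho(d_s)^2$.

\begin{Lemma}\label{dist}
Every compact subset of $M$ lies in $B_s(x_0,D+1)$ for all sufficiently negative $s$. Moreover, $|\nabla^kRm|\le C_n\rho(d_s)^{k+2}$ for $0\le k\le4$.
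\end{Lemma}

\begin{proof}
The distance distortion estimate \cite[Lemma 8.3(b)]{P}, applied with radius $1/\rho(d_s)$, gives
\[
\partial_sd_s\ge\tfrac12d_s-C_n\delta(D+d_s)\ge\tfrac14(d_s-D)
\]
if $\delta$ is small. Hence $d_{s'}\le e^{-(s-s')/4}d_s+D$ for $s'\le s$, which proves the first claim. It also shows that $|Rm|\le9\rho(d_s(x))^2$ on $B_s(x,1)\times(-\infty,s]$, so the second claim follows from Shi's local estimates.
\end{proof}

Let $P_s$ be the orthonormal frame bundle of $\hat g(s)$, and let $N:=\dim P_s$. On $\bigcup_sP_s$ we have the standard horizontal fields $H_1,\dots,H_n$ and the vertical fields given by an orthonormal basis of $\mathfrak{so}(n)$. We call all of these $e_1,\dots,e_N$ and declare them orthonormal. Let $e_0$ be the lift of $\partial_s$ given by Uhlenbeck's trick, and write $[e_a,e_b]=\sum_{d\ge1}c_{ab}^de_d$. Let $\Phi_k$ be the vector of components of $\nabla^kRm$. We recall the following facts; see \cite{Ha}.
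\begin{itemize}
\item The function $c_{ab}^d$ is constant if $e_a$ or $e_b$ is vertical.
\item The field $[H_i,H_j]$ is vertical, with coefficients linear in $\Phi_0$.
\item The horizontal coefficients of $[e_0,H_i]$ are affine in $\Phi_0$, and the vertical ones are linear in $\Phi_1$.
\item We have $(H_i\Phi_k)_i=\Phi_{k+1}$, vertical derivatives of $\Phi_k$ are linear in $\Phi_k$, and
\begin{equation}\label{evol}
\Big(e_0-\sum_iH_iH_i\Big)\Phi_k=\sum_{j=0}^k\Phi_j*\Phi_{k-j}-\frac{k+2}2\Phi_k .
\end{equation}
\end{itemize}

On the bundle spanned by $e_1,\dots,e_N$, define a connection by $\cD_{e_a}Z:=[e_a,Z]$ for $0\le a\le N$. Let $F$ be its curvature. By the Jacobi identity and the definition of $\cD$, for any function $\phi$ we have
\begin{equation}\label{identities}
F(e_a,e_b)Z=-\sum_d(Zc_{ab}^d)\,e_d,\qquad (\cD_{e_a}d\phi)(Z)=Z(e_a\phi).
\end{equation}
The connection is $O(n)$-invariant, and invariant sections are parallel along the fibers. It therefore descends to $E:=TM\oplus\mathfrak{so}(TM)$ over $M\times(-\infty,s_*]$. In spatial directions it is Kostant's connection \cite{Kos},
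\begin{equation}\label{Kostant}
\cD_Y(X,A)=\big(\nabla_YX-AY,\ \nabla_YA-Rm(Y,X)\big),
\end{equation}
whose parallel sections are the jets $(X,\nabla X)$ of Killing fields.

We regard $\mathfrak g$ as a subspace of the fiber $E_s:=E_{(x_0,s)}$. The norm of $X\in\mathfrak g$ in $E_s$ is $\|X\|_t$, where $t=-e^{-s}$. Parallel transport in time is a $C$-bi-Lipschitz map $E_{s-1}\to E_s$. It preserves $\mathfrak g$, since the lift of $X$ commutes with $e_0$.

Define tensor-valued linear maps on $E$ by
\[
\Theta_k(Z):=Z\Phi_k .
\]
These vanish on jets of Killing fields. For a number $\rho\ge1$, put $|(X,A)|_\rho^2:=\rho^2|X|^2+|A|^2$. Below, $\nabla$, $\Delta$ and $\partial_s$ are coupled with $\cD$, and $\partial_s$ acts on tensors through $e_0$.

\begin{Lemma}\label{basic}
We have $\nabla\Theta_k=\Theta_{k+1}$. In the region where $\rho(d_s)\le\rho$, parallel transport along a spatial curve of length $l$ has $|\cdot|_\rho$-norm at most $e^{a\rho l}$, where $a=a(n)$. In the same region, for spatial unit vectors $Y,Y'$, we have
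\begin{gather*}
|\Theta_k\xi|\le C_n\rho^{k+2}|\xi|_\rho\quad(k\le3),\qquad
\big|\big((\partial_s-\Delta)\Theta_k\big)\xi\big|\le C_n\sum_{j\le k}\rho^{k-j+2}|\Theta_j\xi|\quad(k\le2),\\
|F(Y,Y')\xi|_\rho\le C_n|\Theta_0\xi|,\qquad
|(\nabla F)(Y,Y')\xi|_\rho+|F(Y,\partial_s)\xi|_\rho\le C_n\big(\rho|\Theta_0\xi|+|\Theta_1\xi|\big).
\end{gather*}
\end{Lemma}

\begin{proof}
The transport bound follows from (\ref{Kostant}). The second identity in (\ref{identities}) says that differentiating $\Theta_k$ amounts to differentiating $\Phi_k$. Together with (\ref{evol}) and Lemma \ref{dist}, this gives the statements on $\Theta_k$. The bounds on $F$ and $\nabla F$ follow from (\ref{identities}) and the description of the $c_{ab}^d$.
\end{proof}

\section{The Improvement of Symmetry}

By a \emph{path} we mean an $H^1$ curve $\gamma:[0,1]\to M$ with $\gamma(0)=x_0$. At time $s$, let $\cE=\int_0^1|\gamma'|^2$ be its energy, and let $\Pi_\gamma$ be $\cD$-parallel transport along it. For $\xi\in E_s$, put
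\[
T_k:=\Theta_k(\Pi_\gamma\xi),\qquad u_k:=\rho(\sqrt{\cE})^{-k-2}\,T_k .
\]
With $\lambda_0:=\frac1{32}$ and $\lambda_1:=e^{-1/2}\lambda_0$, define two seminorms on $E_s$ by
\begin{align*}
\alpha_s(\xi)&:=\sup_\gamma e^{-\lambda_0\cE}\big(|u_0|^2+|u_1|^2\big)^{1/2},\\
\beta_s(\xi)&:=\sup_\gamma e^{-\lambda_1\cE}\big(|u_0|^2+|u_1|^2+\tfrac12|u_2|^2\big)^{1/2}.
\end{align*}
Reparametrizing a path does not change $T_k$, so it suffices to take paths of constant speed. We require
\begin{equation}\label{small}
2(a+1)\delta\le\lambda_1,\qquad 2a\delta<\lambda_0-\lambda_1 .
\end{equation}

\begin{Lemma}\label{kernel}
We have $\alpha_s(\xi)\le\beta_s(\xi)\le C|\xi|$, and both seminorms have kernel $\mathfrak g$.
\end{Lemma}

\begin{proof}
With $\rho=\rho(\sqrt\cE)$, Lemma \ref{basic} and (\ref{small}) give
\begin{equation}\label{decay}
e^{-\lambda_1\cE}|u_k|\le C_n\rho\, e^{a\rho\sqrt\cE-\lambda_1\cE}|\xi|\le Ce^{-\lambda_1\cE/4}|\xi| .
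\end{equation}
Both seminorms vanish on $\mathfrak g$. Conversely, suppose that $\alpha_s(\xi)=0$. Then the spatial curvature $F$ annihilates $\Pi_\gamma\xi$ for every $\gamma$, so $\Pi_\gamma\xi$ is unchanged under homotopies with fixed endpoints. It therefore defines a parallel section over $\tM$, that is, a Killing field.
\end{proof}

The main estimate bounds the stronger seminorm by the weaker one at an earlier time. The variations in its proof are those of the distance distortion estimate, or of the parallel coupling of Brownian motions, applied to paths which need not be geodesics.

\begin{Proposition}\label{forward}
Let $\xi(s)\in E_s$ be parallel in time, and let $s_0+1\le s_*$. Then
\[
\beta_{s_0+1}\big(\xi(s_0+1)\big)\le C\,\alpha_{s_0}\big(\xi(s_0)\big).
\]
\end{Proposition}

\begin{proof}
For a path $\gamma$ and $s\in[s_0,s_0+1]$, set
\[
\lambda:=\lambda_0e^{-(s-s_0)/2},\qquad v:=|u_0|^2+|u_1|^2+\tfrac12(s-s_0)|u_2|^2,\qquad U(\gamma,s):=e^{-2\lambda\cE}v .
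\]
We may assume that $U\not\equiv0$. For any constant $C'$, the function $e^{-C's}U$ attains its maximum. Indeed, a maximizing sequence has bounded energy by (\ref{decay}), and under weak $H^1$ convergence the transport is continuous and the energy is lower semicontinuous. It suffices to show that, for $C'=C'(n,K)$ large, the maximum is attained only at time $s_0$.

Suppose that it is attained at $(\gamma,s)$ with $s>s_0$. Then $\gamma$ has constant speed $L\ge0$. Write $W:=\sqrt{D^2+L^2}$ and $\rho:=\rho(L)=\delta W$. Let $\sigma\in[0,1]$ be the parameter of $\gamma$, let $l=\sigma L$ be the arclength, and let $\xi(l)$ be the transport of $\xi$ along $\gamma$. Choose a Levi-Civita parallel orthonormal frame $Y_1,\dots,Y_n$ along $\gamma$, and consider the $n$ variations
\[
\gamma_{i,r}(\sigma):=\exp_{\gamma(\sigma)}\big(r\varphi(\sigma)Y_i(\sigma)\big),\qquad \varphi(\sigma):=\min\{1,W\sigma\}.
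\]
They fix $x_0$ and move the endpoint along $n$ orthogonal unit speed geodesics. Let $\partial_i$ and $\partial_i^2$ denote the first and second covariant derivatives in $r$ at $r=0$. Put $\partial:=(\partial_i)_i$ and $\Box:=\partial_s-\sum_i\partial_i^2$.

\emph{Step 1. The energy.} We have $\partial_i\cE=2\int\varphi'\langle Y_i,\gamma'\rangle$ and $\partial_s\cE=L^2-2\int Ric(\gamma',\gamma')$. Since the curves $r\mapsto\gamma_{i,r}(\sigma)$ are geodesics, we also have
\[
\sum_i\partial_i^2\cE=2nW-2\int\varphi^2Ric(\gamma',\gamma').
\]
The part of $\gamma$ where $\varphi<1$ lies in $B_s(x_0,1)$, where $|Ric|\le C_nK$. Consequently,
\begin{equation}\label{energy}
|\partial\cE|\le2L,\qquad|\Box\cE-L^2|\le C_nKW .
\end{equation}
It follows that
\begin{equation}\label{logrho}
|\partial\log\rho(\sqrt\cE)|\le1,\qquad|\Box\log\rho(\sqrt\cE)|\le C_nK\le C_n\rho^2 .
\end{equation}

\emph{Step 2. The transport.} Comparing $U$ at $\gamma$ with its values at the initial segments of $\gamma$, we obtain
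\[
\rho^{-k-2}|\Theta_k\xi(l)|\le\sqrt v\,e^{-\lambda(L^2-l^2)}\le\sqrt v\,e^{-\lambda L(L-l)}\qquad(k=0,1).
\]
If $L\ge D$, then $\lambda L\ge(a+1)\rho$ by (\ref{small}). If $L<D$, then $\rho L\le C$. In either case,
\[
\rho^{-k-2}|\Theta_k\xi(l)|\le b(l):=J\sqrt v\,e^{-(a+1)\rho(L-l)}\qquad(k=0,1),
\]
where $J=1$ if $L\ge D$, and $J=C\ge1$ otherwise.

Transport $\xi$ along the varied paths and at nearby times, and put $\eta_i:=\cD_r\xi$, $\zeta_i:=\cD_r\cD_r\xi$ and $\omega:=\cD_s\xi$. These vanish at $\sigma=0$. Commuting derivatives gives
\begin{align*}
\cD_\sigma\eta_i&=\varphi F(\gamma',Y_i)\xi,\qquad\qquad \cD_\sigma\omega=F(\gamma',\partial_s)\xi,\\
\cD_\sigma\zeta_i&=\varphi^2(\nabla_{Y_i}F)(\gamma',Y_i)\xi+2\varphi F(\gamma',Y_i)\eta_i .
\end{align*}
In the last equation we used $\nabla_r\partial_r=0$ and $F(\nabla_r\partial_\sigma,\partial_r)=F(\varphi'Y_i,\varphi Y_i)=0$. Observe that
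\[
\int_0^le^{a\rho(l-l')}b(l')\,dl'\le\rho^{-1}b(l).
\]
Hence Lemma \ref{basic} yields, first for $\eta_i$ and then for $\zeta_i$ and $\omega$,
\begin{equation}\label{errors}
|\eta_i(l)|_\rho\le C_n\rho\,b(l),\qquad|\zeta_i(l)|_\rho+|\omega(l)|_\rho\le C_n\rho^2b(l).
\end{equation}

\emph{Step 3. The endpoint.} For $k\le2$, at $l=L$ we have
\begin{align*}
\partial_iT_k&=(\nabla_{Y_i}\Theta_k)\xi+\Theta_k\eta_i,\\
\Box T_k&=\big((\partial_s-\Delta)\Theta_k\big)\xi+\Theta_k\Big(\omega-\sum_i\zeta_i\Big)-2\sum_i(\nabla_{Y_i}\Theta_k)\eta_i .
\end{align*}
By Lemma \ref{basic}, (\ref{logrho}) and (\ref{errors}), we obtain
\[
|\partial u_1|\ge\rho|u_2|-C_n\rho J\sqrt v,\qquad
|\Box u_k|\le C_n\rho^2\Big(\sum_{j\le k}|u_j|+J\sqrt v\Big)+C_n|\partial u_k| .
\]
Therefore
\[
\Box|u_k|^2\le-|\partial u_k|^2+C_n\rho^2\Big(\sum_{j\le k}|u_j|^2+J^2v\Big),\qquad
|\partial u_1|^2\ge\tfrac12|u_2|^2-C_n\rho^2J^2v .
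\]
In $\Box v$, the term $\frac12|u_2|^2$ coming from the coefficient $\frac12(s-s_0)$ is thus absorbed by $-|\partial u_1|^2$. We conclude that
\[
\Box v\le C_nJ^2\rho^2v .
\]

\emph{Step 4. The maximum principle.} At $(\gamma,s)$ we have $\partial\log v=2\lambda\,\partial\cE$ and $\Box\log U\ge C'$. Using (\ref{energy}), $\lambda'=-\lambda/2$ and $16\lambda\le\frac12$, we find
\begin{align*}
C'&\le\frac{\Box v}{v}+|\partial\log v|^2-2\lambda'L^2-2\lambda\Box\cE\\
&\le C_nJ^2\rho^2+16\lambda^2L^2-\lambda L^2+C_nKW\\
&\le C_nJ^2(K+\delta^2L^2)-\tfrac12\lambda_1L^2+C_nK\sqrt{D^2+L^2}.
\end{align*}
Our last condition on $\delta$ is $C_n\delta^2\le\lambda_1/4$. Since $J=1$ for $L\ge D$, the right-hand side is then at most $C(n,K)$ for all $L$. This is a contradiction if $C'$ is large.
\end{proof}

Choose a frame $p\in P_s$ over $x_0$. It identifies $\xi\in E_s$ with a vector field $\sum_a\xi^ae_a$ on $P_s$ with constant coefficients. Let $\Exp\xi\in P_s$ be the image of $p$ under the time-one flow of this field. We call $\xi$ \emph{closed} if $\Exp\xi=p$.

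\begin{Lemma}\label{closed}
If $\xi\in E_s$ is closed and $|\xi|\le1$, then $\alpha_s(\xi)\le C|\xi|\,\beta_s(\xi)$.
\end{Lemma}

\begin{proof}
Let $\gamma$ be a path of constant speed $L$. Its horizontal lift from $p$, parametrized by arclength, is an integral curve of a field $\sum_iy^i(l)H_i$ with $|y|=1$. Let $\Psi_l$ be the flow of this field on $P_s$, and put
\[
q(l,r):=\Psi_l(\Exp r\xi),\qquad Z:=\partial_rq,\qquad(l,r)\in[0,L]\times[0,1].
\]
By the definition of $\cD$, we have $\cD_lZ=0$ everywhere and $\cD_rZ=0$ at $l=0$. Thus $Z(l,r)$ is the transport of $\xi$ along a path of length at most $L+1$. With $\rho:=\rho(L+1)$, it follows that
\[
|Z|_\rho\le\rho e^{a\rho L}|\xi|,\qquad|\Theta_jZ|\le b:=2\rho^4e^{\lambda_1(L+1)^2}\beta_s(\xi)\quad(j\le2).
\]
Since $\cD_l\cD_rZ=F(\partial_lq,Z)Z$, Lemma \ref{basic} gives $|\cD_rZ|_\rho\le C_nL\rho e^{2a\rho L}|\xi|\,b$.

For $k\in\{0,1\}$, let $f(r):=\Phi_k(q(L,r))$. Then $f'(0)=\Theta_k(\Pi_\gamma\xi)$. By (\ref{identities}),
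\[
f''=\sum_aZ^a\,Z(e_a\Phi_k)+\Theta_k(\cD_rZ),
\]
so (\ref{small}) implies
\[
|f''|\le C_n(1+L)\rho^4e^{2a\rho L}|\xi|\,b\le Ce^{\lambda_0L^2}|\xi|\,\beta_s(\xi).
\]
As $\xi$ is closed, we have $f(1)=f(0)$, and hence $|f'(0)|\le\sup|f''|$. Taking the supremum over $\gamma$ proves the lemma.
\end{proof}

\begin{Proposition}\label{good}
If $\varepsilon=\varepsilon(n,K)$ is small enough, then there is a sequence $s_i\to-\infty$ such that every closed $\xi\in E_{s_i}$ with $|\xi|\le\varepsilon$ belongs to $\mathfrak g$.
\end{Proposition}

\begin{proof}
Call $s$ \emph{bad} if some closed $\xi\in E_s\setminus\mathfrak g$ has $|\xi|\le\varepsilon$. We may assume that $\dim\mathfrak g<N$. By Lemma \ref{kernel}, $\alpha_s$ and $\beta_s$ are norms on the Euclidean space $E_s/\mathfrak g$. Their unit balls satisfy $\mathcal A_s\supset\mathcal B_s$, and the volume of $\mathcal A_s$ satisfies $c\le|\mathcal A_s|<\infty$. Proposition \ref{forward} gives
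\[
|\mathcal A_s|\ge|\mathcal B_s|\ge c\,|\mathcal A_{s-1}| .
\]

If $s$ is bad, then by Lemma \ref{closed} there is $\xi'\in\mathcal A_s$ with $\beta_s(\xi')\ge(C\varepsilon)^{-1}$. The sets $\frac12(\theta\xi'+\mathcal B_s)$, $\theta\in[0,1]$, lie in $\mathcal A_s$, and two of them are disjoint if their parameters differ by more than $2C\varepsilon$. In this case, therefore,
\[
|\mathcal A_s|\ge c\,\varepsilon^{-1}|\mathcal A_{s-1}| .
\]

Let $k_j$ be the number of bad times among $s_*,s_*-1,\dots,s_*-j+1$. Multiplying the inequalities above, we get
\[
|\mathcal A_{s_*}|\ge c^{j+1}\varepsilon^{-k_j},
\]
where $c\in(0,1)$ is independent of $\varepsilon$. If $\varepsilon\le c^2$, then $\limsup_jk_j/j\le\frac12$, and the proposition follows.
\end{proof}

\section{The Volume Ratio and Noncollapsing}

Let $V(s):=\Vol_{\hat g(s)}B_s(x_0,1)$, and let $z_s(r)$ be the number of closed $\xi\in E_s$ with $|\xi|\le r$.

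\begin{Lemma}\label{count}
For every sufficiently small fixed $\varepsilon=\varepsilon(n,K)$, we have $c\le V(s)z_s(\varepsilon)\le C$ for all $s\le s_*$.
\end{Lemma}

\begin{proof}
If $\phi_r$ is the flow of the constant field $\xi$, then $d\Exp_\xi(\eta)=\int_0^1d\phi_{1-r}(\eta)\,dr$. For $|\xi|\le1$, the matrix of $d\phi_{1-r}$ in the frame $e_a$ is within $C|\xi|$ of the identity. So, for $\varepsilon$ small, the singular values of $d\Exp$ lie in $[\frac12,2]$ on $\{|\xi|\le4\varepsilon\}$. In particular, curves lift through $\Exp$ with at most twice their length, as long as the lift stays in this ball.

Let $r\le\varepsilon$, and let $q=\Exp\xi$ with $|\xi|\le r$. We lift the curve $\theta\mapsto\Exp\theta\xi$ starting from the preimages of $p$, and its reverse starting from the preimages of $q$. By the uniqueness of lifts, $q$ has at least $z_s(r)$ preimages of norm at most $3r$, and at most $z_s(3r)$ preimages of norm at most $r$. The area formula now gives
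\[
\frac{C_n^{-1}r^N}{z_s(3r)}\le\Vol\big(\Exp\{|\xi|\le r\}\big)\le\frac{C_nr^N}{z_s(r)}.
\]
The set in the middle lies over $B_s(x_0,1)$, so $r=\varepsilon/3$ yields the lower bound. It also contains the $r/2$-ball about $p$, and hence an $r/4$-ball in each fiber over $B_s(x_0,r/4)$. Taking $r=\varepsilon$ and using the Bishop--Gromov theorem, we obtain the upper bound.
\end{proof}

As in \cite{ChZ}, we pass from one point to all of space-time by means of the Nash entropy; see also \cite{CMZ}. Write the conjugate heat kernel measure of $g(t)$ as $d\nu_{x,t;t-\tau}=(4\pi\tau)^{-n/2}e^{-f}dg_{t-\tau}$. Then
\[
\cN_{x,t}(\tau):=\int f\,d\nu_{x,t;t-\tau}-\frac n2
\]
is nonincreasing in $\tau$. Ancient solutions have $R\ge0$ by \cite{C}, so Bamler's estimates take the following form. For their validity on complete flows with bounded curvature on compact time intervals, see \cite{MZ,CMZ,Ba2}.

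\begin{Proposition}[Theorems 6.1 and 8.1 and Corollary 5.11 in \cite{Ba1}]\label{Bamler}
On an ancient solution, the following hold.
\begin{enumerate}
\item[(1)] If $R\le r^{-2}$ on $B_{g(t)}(x,r)$, then $\Vol B_{g(t)}(x,r)\ge C_n^{-1}e^{\cN_{x,t}(r^2)}r^n$.
\item[(2)] For every $r>0$, $\Vol B_{g(t)}(x,r)\le C_ne^{\cN_{x,t}(r^2)}r^n$.
\item[(3)] For $t'<t$ and $\tau>0$,
\[
\cN_{y,t'}(\tau)-\cN_{x,t}(t-t'+\tau)\le\sqrt{\frac n{2\tau}}\int d_{g(t')}(y,\cdot)\,d\nu_{x,t;t'}+\frac n2\log\frac{t-t'+\tau}{\tau}.
\]
\end{enumerate}
\end{Proposition}

\begin{Proposition}\label{kappa}
We have $c\limsup_{s\to-\infty}V(s)\le\kappa_*\le C\liminf_{s\to-\infty}V(s)$.
\end{Proposition}

\begin{proof}
The second inequality holds because $R\le r^{-2}$ on $B_s(x_0,r)$ for $r=c$.

For the first, fix $(x,t)$. Choose a smooth nondecreasing function $\psi$ with $\psi=2$ on $[0,1]$, $\psi(r)=r$ for $r\ge3$, and $\psi(r)\ge r$. For $t'\le t_*$, put
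\[
h(\cdot,t'):=|t'|^{1/2}\,\psi\big(|t'|^{-1/2}d_{g(t')}(x_0,\cdot)\big).
\]
We have $|Ric|\le C/|t'|$ on $B_{g(t')}(x_0,|t'|^{1/2})$. Hence \cite[Lemma 8.3(a)]{P} gives $(\partial_{t'}-\Delta)h\ge-C|t'|^{-1/2}$ in the sense of distributions, and so
\[
\frac d{dt'}\int h\,d\nu_{x,t;t'}\ge-C|t'|^{-1/2}.
\]
Integrating from $t'$ to a fixed time before $\min\{t,t_*\}$, we obtain
\[
\limsup_{t'\to-\infty}|t'|^{-1/2}\int d_{g(t')}(x_0,\cdot)\,d\nu_{x,t;t'}\le C .
\]
Now fix $r>0$, and apply parts (3) and (2) of Proposition \ref{Bamler} at $(x_0,t')$ with $\tau=|t'|$. For all sufficiently negative $t'=-e^{-s}$, we get
\[
\cN_{x,t}(r^2)\ge\cN_{x,t}(t-2t')\ge\cN_{x_0,t'}(|t'|)-C\ge\log V(s)-C .
\]
The claim follows from part (1).
\end{proof}

We now fix $\varepsilon=\varepsilon(n,K)$ small enough for Proposition \ref{good}, Lemma \ref{count}, and Lemma \ref{central} below.

\begin{proof}[Proof of Theorem \ref{Main2}]
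Let $X\in\mathfrak g$ have jet $\xi\in E_s$, and let $\tilde p$ be the lift of $p$ over $\tilde x_0$. On the frame bundle of $\tM$, the lift of $X$ commutes with the constant field $\xi$ and agrees with it at $\tilde p$. The two fields thus have the same integral curve through $\tilde p$. An isometry is determined by the image of one frame, so $\xi$ is closed if and only if $\exp X$ is a deck transformation.

Consequently $m(-e^{-s})\le z_s(\varepsilon)$, with equality along the sequence $s_i$ of Proposition \ref{good}. By Lemma \ref{count}, we have $\liminf V\le C/m$ and $\limsup V\ge c/m$. Proposition \ref{kappa} finishes the proof.
\end{proof}

On a noncompact manifold, we must still exclude that the short Killing fields have zeros far from $x_0$.

\begin{Lemma}\label{central}
Let $M$ be simply connected, and let $\varepsilon=\varepsilon(n,K)$ be small. For all sufficiently negative $t$, every nonzero $X\in\mathfrak g$ with $\exp X=\id$ and $\|X\|_t\le\varepsilon$ is central in $\mathfrak g$ and vanishes nowhere.
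\end{Lemma}

\begin{proof}
By (\ref{Kostant}), we have $\|[X,Y]\|_t\le C\|X\|_t\|Y\|_t$ on $\mathfrak g$. So $\operatorname{ad}X$ has norm at most $\frac12$ if $\varepsilon$ is small. Since $e^{\operatorname{ad}X}=\id$, it follows that $X$ lies in the center $\mathfrak z$ of $\mathfrak g$.

For $y\in M$, let $\mathfrak z_y:=\{Y\in\mathfrak z:Y(y)=0\}$. We claim that only finitely many of these subspaces are maximal under inclusion. Suppose that $\mathfrak z_y$ and $\mathfrak z_{y'}$ are maximal, where $y,y'\in B_s(x_0,D+1)$ are at distance less than $r$. The common zero set $S$ of $\mathfrak z_y$ is closed, totally geodesic, and invariant under the flows of $\mathfrak z$. Take a shortest geodesic from $S$ to $y'$, with foot $y''\in S$. If $r=r(n,K)$ is small, then this geodesic contains no focal point of $S$. Each $Y\in\mathfrak z_{y'}$ restricts to an $S$-Jacobi field along it which vanishes at $y'$, and so $Y(y'')=0$. Thus $\mathfrak z_{y''}\supset\mathfrak z_y+\mathfrak z_{y'}$, and maximality gives $\mathfrak z_y=\mathfrak z_{y'}$.

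Points of $B_s(x_0,D+1)$ with distinct maximal subspaces are therefore $r$-separated. By Lemma \ref{dist}, any finite set lies in this ball for some $s$. The claim now follows from the Bishop--Gromov theorem.

Hence there are points $y_1,\dots,y_k$, independent of time, such that every element of $\mathfrak z$ with a zero vanishes at one of them. For $s$ sufficiently negative, they all lie in $B_s(x_0,D+1)$. If $X(y_j)=0$, then $\nabla X(y_j)$ is a nonzero skew-symmetric map whose exponential is the identity, so $|\nabla X(y_j)|\ge2\pi$. But Lemma \ref{basic} gives $|\nabla X(y_j)|\le C\varepsilon$, with $C$ independent of $\varepsilon$. This is impossible for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
Suppose first that $\kappa_*>0$. Then $\pi_1(M)$ is finite. This is known in greater generality \cite{Ba2}, and here it can be seen directly. Given $k$ deck transformations, the corresponding images of $\tilde x_0$ lie in $B_s(\tilde x_0,D+1)$ for $s$ sufficiently negative. Translating the Dirichlet domain, we get $kV(s)\le\Vol B_s(\tilde x_0,D+2)\le C$. By Proposition \ref{kappa}, $k\le C/\kappa_*$. So (1) implies that the flow is collapsed.

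If (2) holds, then the integer multiples of the $X_i$ show that $m=\infty$, and the flow is collapsed by Theorem \ref{Main2}.

Now let $\pi_1(M)$ be finite, and let $\tilde\kappa_*$, $\tilde m(t)$ and $\tilde m$ refer to the flow on $\tM$. Lifting balls and applying Theorem \ref{Main2}, we get
\[
\kappa_*\ge\frac{\tilde\kappa_*}{|\pi_1(M)|}\ge\frac{c}{\tilde m\,|\pi_1(M)|}.
\]
If every isometric circle action on $\tM$ has a fixed point, then $\tilde m=1$ by Lemma \ref{central}. This proves the last assertion of the theorem.

Finally, if $\kappa_*=0$, then $\tilde m(t_i)\to\infty$ for some $t_i\to-\infty$. By the pigeonhole principle, two of the fields counted by $\tilde m(t_i)$ have a difference $X_i\ne0$ with $\|X_i\|_{t_i}\to0$. They commute by Lemma \ref{central}, so $\exp X_i=\id$. By the same lemma, $X_i$ vanishes nowhere for large $i$. Thus (2) holds.
\end{proof}

\section{Applications}

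We shall use two classical results. The first is Gromov's estimate \cite{G}, in the form of \cite[Theorem 5.2]{Y}: if $A$ is a subset of diameter at most $d$ in a complete $n$-manifold $M'$ with $\sec\ge-1$, then $H_*(A)\to H_*(M')$ has rank at most $C(n,d)$. The second is the Margulis lemma, in the form of \cite[Theorem 1]{KW}: if $M'$ is complete and $Ric>-(n-1)$ on $B(x,1)$, then the loops at $x$ shorter than a dimensional constant generate a virtually nilpotent subgroup of $\pi_1(M')$.

\begin{proof}[Proof of Corollary \ref{Euler}]
Smoothing $\log\rho(d_s)$ on the scale $1/\rho(d_s)$ and using Lemma \ref{dist}, we obtain a function $f$ with
\[
|f-\log\rho(d_s)|\le1,\qquad|\nabla f|^2+|\nabla^2f|\le C_n\rho(d_s)^2 .
\]
The metric $e^{2f}\hat g(s)$ is complete and has $|\sec|\le C_n$, and in this metric $B_s(x_0,D+1)$ has diameter at most $C$. Any finite collection of cycles lies in this ball for some $s$. By Gromov's estimate, the total Betti number of $M$ is at most $C$. The same holds for every cover of $M$.

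Next, suppose that a circle acts on $\tM$ without fixed points. Its basic cohomology $H_b^*$ fits into the Gysin sequence
\[
\cdots\to H_b^{k-2}\to H_b^k\to H^k(\tM)\to H_b^{k-1}\to\cdots .
\]
By induction on $k$, each $H_b^k$ is finite-dimensional, and $H_b^k=0$ for $k\ge n$. Taking the alternating sum of dimensions gives $\chi(\tM)=0$. By Theorem \ref{Main1}, the corollary therefore holds for simply connected $M$.

Now let $M$ be homotopy equivalent to a finite complex, with $\chi(M)\neq0$, and put $\Gamma:=\pi_1(M)$. The Euler characteristic is multiplicative under finite covers, so it suffices to prove that $|\Gamma|\le C$. Multiplicativity and the Betti number bound also show that every subgroup of finite index has index at most $C$. It is thus enough to show that $\Gamma$ is residually finite.

By the Margulis lemma, there is $r=r(n,K)>0$ such that the elements moving $\tilde x_0$ by less than $r$ at time $s$ generate a virtually nilpotent subgroup $\Gamma_s$. Let $k=k(n,K)$ bound the cardinality of $r$-separated subsets of $B_s(\tilde x_0,D+1)$. Let $\Sigma\ni1$ be a finite symmetric generating set of $\Gamma$, and choose $s$ so that $\Sigma^k\tilde x_0$ lies in this ball. Then $\Sigma^k$ meets at most $k$ left cosets of $\Gamma_s$. The number of cosets met by $\Sigma^j$ increases strictly with $j$ until all are met, so $[\Gamma:\Gamma_s]\le k$. Hence $\Gamma$ is finitely generated and virtually nilpotent, and therefore residually finite.
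\end{proof}

\begin{proof}[Proof of Corollary \ref{positive}]
If $M$ is noncompact, then it is diffeomorphic to $\mathbb R^n$ by the Gromoll--Meyer theorem, and Corollary \ref{Euler} applies. If $M$ is closed and of even dimension, then $|\pi_1(M)|\le2$ by Synge's theorem, and every Killing field on $\tM$ has a zero by Berger's theorem. The conclusion follows from Theorem \ref{Main1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{four}]
Since $M$ is simply connected and has at most one end, we have $b_1=0$ and $H_c^1(M)=0$. Poincar\'e duality gives $b_3=0$. Hence $\chi(M)\ge1$, and Corollary \ref{Euler} applies.
\end{proof}

\end{document}
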